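\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathcal H}
\newcommand{\lo}{\mathrm{lo}}
\renewcommand{\div}{\operatorname{div}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{On the energy critical fractional Schr\"odinger equation with Hartree type nonlinearity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the defocusing energy critical equation
$$
i\partial_tu=(m^2-\Delta)^{\frac\alpha2}u+\Big(\frac{\psi(\cdot)}{|\cdot|^{2\alpha}}*|u|^2\Big)u\quad\text{in }\R^{1+n}
$$
for all $1<\alpha<2$, $n>2\alpha$ and $m\ge0$. For repulsive kernels, including $\psi=1$, we prove that every finite energy solution is global and scatters, with an explicit space-time bound independent of $m$. Neither symmetry nor smallness of the data is assumed. Global existence in $H^{\alpha/2}$ holds more generally for every even $0\le\psi\in L^\infty$ which is continuous at the origin.
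\end{abstract}

\section{Introduction}

This paper concerns the Cauchy problem
\begin{equation}\label{main}
i\partial_tu=D_m^\alpha u+F(u)\ \text{ in }\R^{1+n},\qquad u(0)=\varphi,
\end{equation}
where $D_m=(m^2-\Delta)^{1/2}$, $m\ge0$, $1<\alpha<2$, and
$$
F(u)=(W*|u|^2)u,\qquad W(x)=\psi(x)|x|^{-2\alpha},\qquad 0\le\psi\le B,\quad \psi\text{ even}.
$$
We assume $n>2\alpha$, which is the condition for $|x|^{-2\alpha}$ to be locally integrable. This is the defocusing case $\gamma=2\alpha$ of the family with kernels $\pm\psi|x|^{-\gamma}$ studied by Cho, Hajaiej, Hwang and Ozawa \cite{chho}. With $U(t)=e^{-itD_m^\alpha}$, solutions are understood in the sense of
\begin{equation}\label{int}
u(t)=U(t)\varphi-i\int_0^tU(t-t')F(u)(t')\,dt'.
\end{equation}

Put $s=\alpha/2$ and $\|f\|_\HH=\|D_m^sf\|_{L^2}$. Thus $\HH=H^s$ if $m>0$, and $\HH=\dot H^s$ if $m=0$. The flow preserves the mass $\|u\|_{L^2}^2$, when it is finite, and the energy
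$$
E(u)=\frac12\|u\|_\HH^2+\frac14\int(W*|u|^2)|u|^2\,dx .
$$
The map $u\mapsto a^{\frac{n-\alpha}2}u(a^\alpha t,ax)$ replaces $(m,\psi)$ by $(am,\psi(a\,\cdot))$ and leaves the energy unchanged. So the problem is energy critical, and these two laws alone do not give global existence.

In \cite[Theorem 4.3]{chho} the defocusing problem is solved globally in $H^{s}$ for $\gamma<\min(2\alpha,n)$. At $\gamma=2\alpha$ that paper needs small data, together with either extra regularity (Theorem 4.5 there) or radial symmetry and $\alpha\ge\frac{2n}{2n-1}$ (Theorem 5.2 there). Small data theory was developed further in \cite{cho1,hy}, and a local theory for random data at $\gamma=2\alpha$ in \cite{hw}. The large data results that we have found in the literature on energy critical fractional equations concern radial solutions with $m=0$: see \cite{gswz} for the power nonlinearity and \cite{chs,cho2} for the focusing Hartree nonlinearity.

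For $\alpha=2$ the radial assumption was removed by Miao, Xu and Zhao \cite{mxz}, following \cite{ckstt}; see \cite{sz,ch} for recent work on focusing problems. These proofs rest on interaction Morawetz estimates. If $h(\xi)=(m^2+|\xi|^2)^s$, the kinetic term in the interaction Morawetz identity has the symbol $(\nabla^2|x|)(\xi-\xi',\nabla h(\xi)-\nabla h(\xi'))$. For $\alpha<2$ this changes sign.

Our aim is to treat arbitrary data at $\gamma=2\alpha$, in the whole range of $n$, $\alpha$ and $m$. We call $W$ \emph{repulsive} if $\psi$ is radial, is $C^1$ away from the origin, and
\begin{equation}\label{rep}
-B\le\rho\,\psi'(\rho)\le2\alpha\,\psi(\rho)\qquad(\rho>0).
\end{equation}
The second inequality says that $W$ is radially nonincreasing. Examples are $\psi=1$ and $\psi=e^{-|x|}$. Our main result, Theorem \ref{thm1}, states that for such kernels every $\varphi\in\HH$ gives a global solution which scatters, and
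\begin{equation}\label{bound}
\int_\R\big\||x|^{-2\alpha}*|u(t)|^2\big\|_{L^\infty}\,dt\le\exp\exp\big((2+E(\varphi))^C\big),\qquad C=C(n,\alpha,B).
\end{equation}

In Section 2 we prove a trilinear estimate at the energy regularity. A bilinear estimate compensates for the loss of derivatives in the non-radial Strichartz estimates. Section 3 contains the resulting local theory.

In Section 4 we prove \eqref{bound}. The outline is that of Bourgain \cite{bo} and Tao \cite{tao} for radial solutions with $\alpha=2$, and the new part is a substitute for their Morawetz inequality. We integrate the local momentum law in time. The integrated stress is a nonnegative symmetric matrix field whose divergence is small at most scales. By Serre's compensated integrability \cite{se1,se2}, its determinant cannot concentrate on a thin set. On the other hand, a long chain of concentrating bubbles deposits positive definite stress on a set which looks at most $\alpha$-dimensional, and $\alpha<n$. No control of the motion of the bubbles is needed.

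Several ingredients of this step are borrowed. The resolvent form of the fractional stress goes back to \cite{bhl}, the stress of a pair force to \cite{ik}, and the removal of low frequencies to \cite{ckstt}. The count over scales is the device of local entropy averages \cite{hs}. A qualitative form of the underlying principle for measures is in \cite{dr}.

In the last section we drop \eqref{rep} and obtain global existence whenever $\psi$ is continuous at the origin.

Finally we fix some notation. We write $\|\cdot\|_p$ for the norm of $L^p(\R^n)$, and set
$$
d(p)=n\Big(\frac12-\frac1p\Big),\qquad q=\frac{2n}{n-\alpha},\qquad r=\frac{2n}{n-2\alpha}.
$$
Thus $d(q)=s$, $d(r)=\alpha$, and $\HH\subset\dot H^s\subset L^q$. The symbol of $P_{\le M}$ is $\vartheta(\xi/M)$, where $\vartheta$ is smooth and radial, equals $1$ for $|\xi|\le1$, and vanishes for $|\xi|\ge2$. We put $P_{>M}=1-P_{\le M}$. Constants $C$, $c$, and those implicit in $\lesssim$, depend only on $n,\alpha,B$ unless stated otherwise. They never depend on $m$.

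\section{Strichartz estimates}

Let $N$ run over $2^{\mathbb Z}$ if $m=0$, and over $\{m,2m,4m,\dots\}$ if $m>0$. Put $P_N=P_{\le N}-P_{\le N/2}$, except that $P_m=P_{\le m}$ when $m>0$, and write $f_N=P_Nf$. Then $\|f_N\|_\HH\sim N^s\|f_N\|_2$. After scaling to $N=1$, the function $h$ is smooth near the support of the symbol of $P_N$ and has positive definite Hessian there, uniformly in $m$. Stationary phase and interpolation give
\begin{equation}\label{disp}
\|U(t)f_N\|_p\lesssim N^{2d(p)}(1+N^\alpha|t|)^{-d(p)}\|f_N\|_{p'},\qquad 2\le p\le\infty .
\end{equation}

On a time interval $I$ we define
\begin{gather*}
a_N(u)=\|u_N\|_{L^\infty\HH}+\|(i\partial_t-D_m^\alpha)u_N\|_{L^1\HH},\\
\|u\|_{X(I)}^2=\sum_Na_N(u)^2,\qquad \|G\|_{Y(I)}^2=\sum_N\|G_N\|_{L^1\HH}^2 .
\end{gather*}
Then $X(I)\subset C(I;\HH)$, $L^1\HH\subset Y$, and $\|u\|_X\lesssim\|u(t_0)\|_\HH+\|(i\partial_t-D_m^\alpha)u\|_Y$ for $t_0\in I$.

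\begin{lemma}
If $d(p)>1$, then
\begin{equation}\label{str}
\|u_N\|_{L^2L^p}\lesssim_p N^{d(p)-\alpha}a_N(u).
\end{equation}
If $N'\ll N$, then
\begin{equation}\label{bil}
\|u_Nv_{N'}\|_{L^2_{t,x}}\lesssim (N')^{\frac n2-\alpha}(N'/N)^{\frac{\alpha-1}2}N^{-s}a_N(u)a_{N'}(v).
\end{equation}
\end{lemma}
\begin{proof}
By Duhamel's formula and Minkowski's inequality it suffices to consider free solutions. The bound in \eqref{disp} is integrable in $t$ when $d(p)>1$, so \eqref{str} follows from $TT^*$ and Young's inequality. For \eqref{bil} we use Plancherel's theorem, the Cauchy--Schwarz inequality, and
$$
\int_{|\xi|\le2N'}\delta\big(\tau-h(\zeta-\xi)-h(\xi)\big)\,d\xi\lesssim (N')^{n-1}N^{1-\alpha},\qquad|\zeta|\sim N .
$$
The last bound holds because the $\xi$-derivative of the argument of $\delta$ in the direction $\zeta/|\zeta|$ is $\gtrsim N^{\alpha-1}$.
\end{proof}

For $0\le\theta\le1$ let $L_\theta=L_t^{2/(1-\theta)}L_x^{p_\theta}$, where $d(p_\theta)=(1-\theta)\alpha$. Interpolation between $L^2L^r$ and $L^\infty L^2$ gives $\|u_N\|_{L_\theta}\lesssim N^{-\theta s}a_N(u)$. We fix a small $\theta=\theta(n,\alpha)>0$, subject to two conditions which appear below, and put
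$$
b_N(u)=N^{\theta s}\|u_N\|_{L_\theta},\qquad\|u\|_{S(I)}=\sup_Nb_N(u)\lesssim\|u\|_{X(I)} .
$$
For $u\in X$, the norm $\|u\|_{S(I)}$ depends continuously on the endpoints of $I$. For disjoint intervals $I_j\subset I$,
\begin{equation}\label{count}
\sum_j\|u\|_{S(I_j)}^{2/(1-\theta)}\lesssim\|u\|_{X(I)}^{2/(1-\theta)} .
\end{equation}
The first condition on $\theta$ is $d((1-\theta)p_\theta)>1$. Then H\"older's inequality and \eqref{str} give
\begin{equation}\label{inv}
b_N(u)\lesssim\big(N^{-\frac{n-\alpha}2}\|u_N\|_{L^\infty_{t,x}}\big)^\theta a_N(u)^{1-\theta}.
\end{equation}

We use the Hardy--Littlewood--Sobolev inequality in the form
\begin{equation}\label{hls}
\iint\frac{|f_1f_2|(x)\,|f_3f_4|(y)}{|x-y|^{2\alpha}}\,dxdy\lesssim\prod_{i=1}^4\|f_i\|_{p_i},
\end{equation}
where $d_i=d(p_i)\ge0$, $\sum d_i=2\alpha$, $d_1+d_2>0$ and $d_3+d_4>0$. In particular $\|F(f)\|_{q'}\lesssim\|f\|_q^3$. Write $T(f_1,f_2,f_3)=(W*(f_1\bar f_2))f_3$.

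\begin{lemma}\label{tri}
For any bounded $\psi$,
\begin{equation}\label{trilinear}
\|T(u^1,u^2,u^3)\|_Y\lesssim\|\psi\|_\infty\sum_{i=1}^3\|u^i\|_X\prod_{l\ne i}\|u^l\|_X^{1/4}\|u^l\|_S^{3/4}.
\end{equation}
Moreover,
\begin{equation}\label{pot}
\int_I\big\||x|^{-2\alpha}*|u|^2\big\|_\infty\,dt\lesssim\|u\|_{X(I)}^2 .
\end{equation}
\end{lemma}
\begin{proof}
For $R\in2^{\mathbb Z}$ put $\omega_R(f)=R^{-\alpha}\sup_y\|f\|_{L^2(B(y,R))}$, and let $[x]=\max(x,1/x)$. Apply H\"older's inequality and \eqref{str}, once with $1<d(p)<\alpha$ and once with $p=\infty$. Since $\alpha<n/2$, we get
\begin{equation}\label{om}
\|\omega_R(u_N)\|_{L^2_t}\lesssim[NR]^{-c}a_N(u).
\end{equation}
The left side of \eqref{pot} is $\lesssim\sum_R\|\omega_R(u)\|^2_{L^2_t}$, so \eqref{pot} follows from Young's inequality.

For \eqref{trilinear} we may assume $|\psi|\le1$. Localize the three factors to frequencies $N_1\ge N_2\ge N_3$, in any order, and denote the corresponding norms by $a_1,a_2,a_3$ and $b_2,b_3$. Let $f$ be the factor of frequency $N_1$. Let $T_R$ be the part of $T$ coming from $R/2<|x-y|\le R$. When $T_R$ is paired with a test function, at least one of the other two factors is evaluated at the variable opposite to that of $f$. Call it $g$, and call the remaining factor $g'$. By the Cauchy--Schwarz inequality,
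$$
\|T_R\|_2\lesssim R^{-\alpha}\Big(\iint_{|x-y|\le R}|f(x)|^2|g(y)|^2\,dxdy\Big)^{1/2}\omega_R(g').
$$
The square root is at most $R^\alpha\omega_R(g)\|f\|_2$. Hence \eqref{om} gives
$$
N_1^s\|T_R\|_{L^1L^2}\lesssim[N_2R]^{-c}[N_3R]^{-c}a_1a_2a_3 .
$$
If $N_2\ll N_1$, we can instead apply \eqref{bil} to $f(\cdot+z)g$ for each $|z|\le R$. This gives
$$
N_1^s\|T_R\|_{L^1L^2}\lesssim[N_2R]^{n/2}(N_2/N_1)^{\frac{\alpha-1}2}a_1a_2a_3 .
$$
Take a geometric mean with a small weight on the second bound, use $[N_2R][N_3R]\ge N_2/N_3$, and sum over $R$. For some $c_1>0$ independent of $\theta$,
\begin{equation}\label{gain}
N_1^s\|T\|_{L^1L^2}\lesssim(N_3/N_1)^{c_1}a_1a_2a_3 .
\end{equation}
On the other hand, apply \eqref{hls} with $f\in L_{1-2\theta}$ and $g,g'\in L_\theta$. This gives
$$
N_1^s\|T\|_{L^1L^2}\lesssim(N_1/N_3)^{\alpha\theta}a_1b_2b_3 .
$$
The second condition on $\theta$ is $6\alpha\theta\le c_1$. Combining the last two estimates with weights $1/4$ and $3/4$, we obtain
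$$
\|P_NT\|_{L^1\HH}\lesssim(N/N_1)^s(N_3/N_1)^{c_1/8}\,a_1(a_2a_3)^{1/4}(b_2b_3)^{3/4}.
$$
The left side vanishes unless $N\lesssim N_1$. Now sum over $N_2,N_3\le N_1$, and apply Young's inequality in $N$ and $N_1$.
\end{proof}

\section{Existence I: local theory}

From \eqref{trilinear} we have
\begin{align}
\|F(u)\|_Y&\lesssim\|u\|_X^{3/2}\|u\|_S^{3/2},\label{F1}\\
\|F(u)-F(v)\|_Y&\lesssim(\|u\|_X+\|v\|_X)^{5/4}(\|u\|_S+\|v\|_S)^{3/4}\|u-v\|_X.\label{F2}
\end{align}

\begin{proposition}\label{local}
Let $\varphi\in\HH$. Then \eqref{int} has a solution $u$ on a maximal open interval $I_{\max}$, with $u\in X(I)$ for every compact $I\subset I_{\max}$. It has the following properties.

\noindent$(1)$ It is unique among solutions in $C(I;\HH)$ for which the left side of \eqref{pot} is finite.

\noindent$(2)$ If $\|u\|_{X(I)}$ is bounded independently of $I$, then $I_{\max}=\R$ and $U(-t)u(t)$ converges in $\HH$ as $t\to\pm\infty$.

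\noindent$(3)$ Let $I$ be compact, $t_0\in I\cap I_{\max}$ and $\|v\|_{X(I)}\le L$. If
$$
\varepsilon=\|u(t_0)-v(t_0)\|_\HH+\|(i\partial_t-D_m^\alpha)v-F(v)\|_{Y(I)}\le\varepsilon_0(L),
$$
then $I\subset I_{\max}$ and $\|u-v\|_{X(I)}\le C(L)\varepsilon$.

\noindent$(4)$ If $\varphi\in H^\infty=\bigcap_kH^k$, then $u\in C^1(I_{\max};H^\infty)$. The energy is conserved for every $\varphi\in\HH$, and the mass is conserved if $\varphi\in L^2$.
\end{proposition}
\begin{proof}
Let $\eta$ be small in terms of $\|\varphi\|_\HH$, and choose $I$ so short that $\|U(t)\varphi\|_{S(I)}\le\eta$. By \eqref{F1} and \eqref{F2}, the right side of \eqref{int} is a contraction on $\{\|u\|_X\le C\|\varphi\|_\HH,\ \|u\|_S\le2\eta\}$.

Since $F(u)\in L^\infty L^{q'}$, the low frequencies of the Duhamel integral lie in $L^2$. Hence $u-U(t)\varphi\in C(I;L^2)$. The Cauchy--Schwarz inequality gives
$$
\|F(u)-F(v)\|_2\lesssim\big\||x|^{-2\alpha}*(|u|^2+|v|^2)\big\|_\infty\|u-v\|_2 ,
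$$
and $(1)$ follows from Gronwall's inequality.

If the $X$ norm stays bounded up to an endpoint of $I_{\max}$, then $U(-t)u(t)$ has a limit in $\HH$ there. At a finite endpoint the solution could then be continued. This proves $(2)$.

For $(3)$, use \eqref{count} to divide $I$ into $O_L(1)$ intervals on which $\|v\|_S$ is small in terms of $L$. On each of them, \eqref{F2} and a continuity argument bound $\|u-v\|_X$ by a constant times the sum of $\varepsilon$ and the initial difference. Iterate this bound.

The proof of Lemma \ref{tri} also gives $\|D_m^\sigma F(u)\|_Y\lesssim_\sigma\|D_m^\sigma u\|_X\|u\|_X^{1/2}\|u\|_S^{3/2}$ for $\sigma\ge0$, so regularity persists. For $H^\infty$ solutions the conservation laws follow by differentiation. They extend to general data by $(3)$ and the $L^2$ estimate above.
\end{proof}

\section{Existence II: repulsive kernels}

\begin{theorem}\label{thm1}
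Let $1<\alpha<2$, $n>2\alpha$, $m\ge0$, and let $W$ be repulsive. For every $\varphi\in\HH$, the solution of \eqref{main} is global and satisfies
$$
\|u\|_{X(\R)}\le\exp\exp\big((2+E(\varphi))^C\big),\qquad C=C(n,\alpha,B).
$$
In particular \eqref{bound} holds, and there are $\varphi^\pm\in\HH$ such that
$$
\|u(t)-U(t)\varphi^\pm\|_\HH\to0\quad\text{as }t\to\pm\infty .
$$
\end{theorem}

The proof occupies the rest of this section. By Proposition \ref{local} and density, it is enough to bound $\|u\|_{X(I_0)}$ for an $H^\infty$ solution on a compact interval $I_0=[t_-,t_+]$.

Put $\Lambda=2+E(\varphi)$. We write $x\preceq y$ for $x\le\Lambda^Cy$, and $x\asymp y$ for $x\preceq y\preceq x$. Thus $\|u(t)\|_\HH^2\le2\Lambda$ and $\|F(u)(t)\|_{q'}\preceq1$. Condition \eqref{rep} is invariant under scaling, so we may rescale freely.

\subsection{Concentration}

Let $\eta=\Lambda^{-C_0}$ with $C_0$ a large fixed constant. Divide $I_0$ into consecutive intervals $I_j=[t_j,t_{j+1}]$, $1\le j\le J$, such that $\|u\|_{S(I_j)}=\eta$ for $j<J$ and $\|u\|_{S(I_J)}\le\eta$. By \eqref{F1} and a continuity argument,
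\begin{equation}\label{piece}
\|u\|_{X(I_j)}\lesssim\Lambda^{1/2},\qquad\|F(u)\|_{Y(I_j)}\lesssim\Lambda^{3/4}\eta^{3/2}\ll\eta .
\end{equation}
So our task is to bound $J$. Let $u_\pm=U(t-t_\pm)u(t_\pm)$. We call $I_j$ \emph{regular} if $j<J$ and $\|u_\pm\|_{S(I_j)}\le\eta/8$ for both signs. By \eqref{count}, the number of other intervals is $\preceq1$.

\begin{lemma}\label{bubble}
For each regular $I_j$ there are a frequency $N_j$, a point $x_j$, and an interval $I_j'\subset I_j$ such that $|I_j'|\asymp|I_j|\asymp N_j^{-\alpha}$ and
$$
|u_{N_j}(t,x_j)|\succeq N_j^{\frac{n-\alpha}2}\qquad\text{for all }t\in I_j' .
$$
\end{lemma}
\begin{proof}
On one of the two halves of $I_j$ we have $b_N(u)\ge3\eta/8$ for some $N$. Suppose it is the right half. The other case is symmetric, with $u_+$ in place of $u_-$. Put
$$
v(t)=U(t-t_j)u(t_j)-u_-(t)=-i\int_{t_-}^{t_j}U(t-t')F(u)(t')\,dt' .
$$
Then $\|v\|_X\preceq1$. By \eqref{piece} and regularity, $b_N(v)\ge\eta/8$ on the right half.

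By \eqref{hls}, for every $y$,
$$
\|F(u)(\cdot+y)-F(u)\|_{r'}\lesssim\|u\|_q^2\|u(\cdot+y)-u\|_2\preceq|y|^s .
$$
Hence $\|P_NF(u)\|_{r'}\preceq N^{-s}$. For $N=m>0$ this follows instead from $\|F(u)\|_{r'}\lesssim\|u\|_q^2\|u\|_2$. Since $d(r)=\alpha>1$, Bernstein's inequality and \eqref{disp} give, on the right half,
$$
\|v_N(t)\|_\infty\preceq N^{\frac nr+2\alpha-s}\int_{|I_j|/2}^\infty(N^\alpha\tau)^{-\alpha}\,d\tau\lesssim N^{\frac{n-\alpha}2}(N^\alpha|I_j|)^{1-\alpha}.
$$
Comparison with \eqref{inv} shows that $N^\alpha|I_j|\preceq1$. Bernstein's inequality also gives $b_N(u)\preceq(N^\alpha|I_j|)^{(1-\theta)/2}$, so $N^\alpha|I_j|\succeq1$.

By \eqref{inv} again, $|u_N|\succeq N^{(n-\alpha)/2}$ at some point of $I_j\times\R^n$. The equation gives $\|\partial_tu_N\|_\infty\preceq N^{\alpha+(n-\alpha)/2}$, so this lower bound persists for a time $\asymp N^{-\alpha}$.
\end{proof}

\subsection{The stress tensor}

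Fix a Schwartz function $\phi\ge0$ with $\widehat\phi$ supported in the unit ball and $\phi\ge1$ on $B(0,1+\sqrt n)$. For $M\in2^{\mathbb Z}$ put
$$
\phi_M=M^n\phi(M\,\cdot),\qquad w=P_{>M}u,\qquad w_\mu=(\mu+D_m^2)^{-1}w,\qquad c_s=\frac{\sin\pi s}{\pi}.
$$
The kinetic stress is
$$
\mathsf K=2c_s\int_0^\infty\mu^s\Re(\nabla\bar w_\mu\otimes\nabla w_\mu)\,d\mu .
$$
The potential stress is the matrix valued measure $\mathsf V$ given, with $z=x-y$, by
$$
\langle\mathsf V,\Xi\rangle=\frac12\iint\frac{-W'(|z|)}{|z|}\int_0^1z\cdot\Xi(y+\tau z)z\,d\tau\;|u(x)|^2|u(y)|^2\,dxdy .
$$
Both are symmetric and nonnegative. For $\mathsf V$ this is a consequence of \eqref{rep}. We set
$$
\mathsf T_M=\phi_M*(\mathsf K+\mathsf V),\qquad \mathsf p_M=\phi_M*\Im(\bar w\nabla w).
$$

\begin{lemma}\label{mom}
We have $\partial_t\mathsf p_M+\div\mathsf T_M=\mathsf r_M$, where at each time
$$
\|\mathsf T_M\|_1\preceq1,\qquad\|\mathsf p_M\|_1\preceq M^{1-\alpha},\qquad\sum_{M\in2^{\mathbb Z}}\big(M^{-1}\|\mathsf r_M\|_1\big)^2\preceq1 .
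$$
\end{lemma}
\begin{proof}
For $\lambda>0$ we have
\begin{equation}\label{res}
\lambda^s=c_s\int_0^\infty\mu^{s-1}\frac{\lambda}{\lambda+\mu}\,d\mu,\qquad s\lambda^{s-1}=c_s\int_0^\infty\frac{\mu^s}{(\lambda+\mu)^2}\,d\mu .
\end{equation}
The second identity gives $\|\mathsf K\|_1\lesssim\|u\|_{\dot H^s}^2$. Since $|z||W'|\lesssim|z|^{-2\alpha}$, the total mass of $\mathsf V$ is $\lesssim\|u\|_q^4$. This proves the first bound.

Let $\|\zeta\|_\infty\le1$. Multiplication by $\phi_M(-\,\cdot)*\zeta$ is bounded, uniformly in $M$, for the norm $\|(M^2-\Delta)^{\sigma/2}f\|_2$ with $\sigma=0,1$. By interpolation the same holds for $\sigma=1/2$. As $w$ has frequencies $\ge M$ and $s>1/2$, duality gives $\|\mathsf p_M\|_1\lesssim\|w\|_{\dot H^{1/2}}^2\preceq M^{1-\alpha}$.

Put $\{f,g\}=\Re(\bar f\nabla g-\bar g\nabla f)$, which is antisymmetric in $f$ and $g$. Write $F=F(u)$, $u_\lo=P_{\le M}u$ and $F_\lo=P_{\le M}F$. Then
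$$
\partial_t\Im(\bar w\nabla w)=\{D_m^\alpha w,w\}+\{F,u\}-\{F,u_\lo\}-\{F_\lo,w\}.
$$
By \eqref{res} and $w=(\mu+m^2-\Delta)w_\mu$,
$$
\{D_m^\alpha w,w\}=c_s\int_0^\infty\mu^s\{-\Delta w_\mu,w_\mu\}\,d\mu=-\div\mathsf K+\frac12\nabla\Delta\Theta,
$$
where $\Theta=c_s\int_0^\infty\mu^s|w_\mu|^2d\mu$. Here $\|\Theta\|_1\lesssim M^{\alpha-2}\|w\|_2^2$.

Next, $\{F,u\}=-|u|^2\nabla(W*|u|^2)=-\div\mathsf V$. To see this, test against a smooth vector field $\zeta$, symmetrize in $x$ and $y$, and write $\zeta(x)-\zeta(y)=\int_0^1(z\cdot\nabla)\zeta(y+\tau z)\,d\tau$. One may first truncate $W$ near the origin and then use dominated convergence. Therefore
$$
\mathsf r_M=\phi_M*\Big(\frac12\nabla\Delta\Theta-\{F_\lo,w\}-\{F,u_\lo\}\Big).
$$

The first term has $L^1$ norm $\lesssim M^{1+\alpha}\|w\|_2^2\preceq M^{1+s}\|w\|_2$. The second has the same bound, because
$$
\{F_\lo,w\}=\nabla\Re(\bar F_\lo w)-2\Re(\bar w\nabla F_\lo),\qquad\|F_\lo\|_2\lesssim M^s\|F\|_{q'} .
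$$
In the third term, the support of $\widehat\phi$ allows us to replace $F$ by $P_{\le4M}F$. H\"older's inequality now gives
$$
M^{-1}\|\mathsf r_M\|_1\preceq M^s\|P_{>M}u\|_2+M^{-1}\|\nabla P_{\le M}u\|_{\dot H^s}+M^{-1}\|\nabla P_{\le4M}F\|_{q'} .
$$
By Plancherel's theorem, the first two sequences on the right have $\ell^2$ norm $\lesssim\|u\|_{\dot H^s}$. The third has $\ell^2$ norm $\lesssim\|F\|_{\dot B^0_{q',2}}\lesssim\|F\|_{q'}$, since $1<q'<2$.
\end{proof}

The next lemma says that a bubble exerts stress in every direction.

\begin{lemma}\label{ell}
There is $C_1$ with the following property. If $I_j$ is regular, $t\in I_j'$ and $M\le\Lambda^{-C_1}N_j$, then
$$
\mathsf T_M(t,x)\succeq M^n\,\mathrm{Id}\qquad\text{for }|x-x_j|\le\sqrt n/M .
$$
\end{lemma}
\begin{proof}
Rescale and translate so that $N_j=1$ and $x_j=0$. Then $m\le1$. Let $f=P_{N_j}w(t)$. Since $\|P_{\le M}u\|_\infty\preceq M^{(n-\alpha)/2}$, Lemma \ref{bubble} gives $|f(0)|\succeq1$ if $C_1$ is large.

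Fix a unit vector $e$. As $\widehat f$ is supported in $|\xi|\le2$, we have $\sum_{l\in\mathbb Z}|f(le)|^q\lesssim\|f\|_q^q\preceq1$. So $|f(le)|\le|f(0)|/2$ for some $1\le l\preceq1$. Consequently $|\partial_ef(y)|\succeq1$ at some point $y$ with $|y|\preceq1$, and we may assume $|y|\le1/(2M)$.

For $1\le\mu\le2$ we have $\partial_ef=\Phi_\mu*\partial_ew_\mu$, where the $\Phi_\mu$ form a bounded set of Schwartz functions. Hence
$$
1\preceq\|\partial_ew_\mu\|_{L^2(B(0,1/M))}+M\|\nabla w_\mu\|_2 .
$$
The last term is $\preceq M$ and is absorbed if $C_1$ is large. Since $\mathsf V\ge0$, for $|x|\le\sqrt n/M$ we obtain
$$
e\cdot\mathsf T_M(t,x)e\gtrsim M^n\int_1^2\|\partial_ew_\mu\|_{L^2(B(0,1/M))}^2\,d\mu\succeq M^n .\qedhere
$$
\end{proof}

\subsection{Existence of a long interval}

We recall the inequality of Serre \cite{se1,se2}. If $n\ge2$ and $\mathsf S$ is a smooth, compactly supported field of nonnegative symmetric $n\times n$ matrices on $\R^n$, then
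\begin{equation}\label{serre}
\big\|(\det\mathsf S)^{1/n}\big\|_{\frac n{n-1}}\le C_n\|\div\mathsf S\|_1 .
\end{equation}
We need a localized form of it.

\begin{lemma}\label{thin}
Let $\mathsf S$ be smooth, symmetric and nonnegative. Suppose that $|\Omega\cap Q|\le\sigma|Q|$ for every dyadic cube $Q$ of side $L$. Then
$$
\int_\Omega(\det\mathsf S)^{1/n}\,dx\lesssim\sigma^{1/n}\big(\|\mathsf S\|_1+L\|\div\mathsf S\|_1\big).
$$
\end{lemma}
\begin{proof}
Let $0\le\chi_Q\in C_c^\infty(2Q)$ equal $1$ on $Q$, with $|\nabla\chi_Q|\lesssim1/L$. Apply H\"older's inequality and \eqref{serre} to $\chi_Q\mathsf S$. The integral over $\Omega\cap Q$ is then $\lesssim\sigma^{1/n}\int_{2Q}(|\mathsf S|+L|\div\mathsf S|)$. Sum over $Q$.
\end{proof}

We call a nonempty collection of consecutive regular intervals a \emph{run}. The following proposition is the main step.

\begin{proposition}\label{long}
There is $\delta=\exp(-\Lambda^C)$ such that every run of total length $\tau$ contains an interval of length at least $\delta\tau$.
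\end{proposition}
\begin{proof}
Let $I$ be the union of the run, and rescale so that $|I|=1$. Let $Z\ge Z_0=\Lambda^{C_2}$, where $C_2$ is large. Consider
$$
\mathcal G=\{j:\ I_j\subset I,\ 2^{-3\alpha Z/2}<|I_j|\le2^{-\alpha Z}\},\qquad\nu=\sum_{j\in\mathcal G}|I_j|\,\delta_{x_j},
$$
where $\delta_x$ is the Dirac mass at $x$. We claim that
\begin{equation}\label{claim}
\nu(\R^n)\preceq Z^{-1/32},
\end{equation}
with a constant independent of $C_2$. Granting this, sum over $Z=(3/2)^lZ_0$, $l\ge0$. The intervals with $|I_j|\le2^{-\alpha Z_0}$ then have total length $\preceq Z_0^{-1/32}$. This is less than $1$ if $C_2$ is large, and the proposition follows.

Let $A$ be the largest power of $2$ not exceeding $Z^{1/4}$, and define $H$ by $A^H=2^Z$. Since $Z$ is large, $A\le H^{1/2}$. By a cube of generation $i$ we mean a half-open dyadic cube of side $A^{-i}$. Its parent is the cube of generation $i-1$ containing it. We consider the generations $1\le i\le\frac{19}{20}H$.

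Call a cube $Q$ \emph{heavy} if $\nu(Q)>0$ and $\nu(Q)\ge A^{-7n/8}\nu(\text{parent of }Q)$. Let $\Omega_i$ be the union of the heavy cubes of generation $i$. A cube has $A^n$ children, of which at most $A^{7n/8}$ are heavy. So $\Omega_i$ occupies a fraction at most $A^{-n/8}$ of each cube of generation $i-1$.

We first bound $\sum_i\nu(\Omega_i)$ from below. Let $j\in\mathcal G$. Since $\alpha<n/2$, every cube containing $x_j$ has $\nu$-measure between $|I_j|\ge A^{-3nH/4}$ and $1$. Along the nested cubes containing $x_j$, the measure never increases, and it drops by more than the factor $A^{7n/8}$ at each cube which is not heavy. Thus at most $6H/7$ of these cubes are not heavy, and at least $H/20$ are heavy. Hence
\begin{equation}\label{lower}
\sum_i\nu(\Omega_i)\ge\frac H{20}\,\nu(\R^n).
\end{equation}

For the upper bound fix $i$, and put $M=A^i$ and $\mathsf S=\int_I\mathsf T_M\,dt$. For $j\in\mathcal G$ we have $N_j\succeq2^Z$, while $M\le2^{19Z/20}$. So Lemma \ref{ell} applies if $C_2$ is large. The intervals $I_j'$ do not overlap, $|I_j'|\succeq|I_j|$, and $\mathsf T_M\ge0$ at all times. Therefore $\mathsf S\succeq M^n\nu(Q)\,\mathrm{Id}$ on each cube $Q$ of generation $i$, and
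$$
\nu(\Omega_i)\preceq\int_{\Omega_i}(\det\mathsf S)^{1/n}\,dx .
$$
Integrating the identity of Lemma \ref{mom} over $I$, we get
$$
\|\mathsf S\|_1\preceq1,\qquad\|\div\mathsf S\|_1\preceq M^{1-\alpha}+\int_I\|\mathsf r_M\|_1\,dt .
$$
Apply Lemma \ref{thin} with $L=A/M$ and $\sigma=A^{-n/8}$. Since $AM^{-\alpha}\le1$,
$$
\nu(\Omega_i)\preceq A^{-1/8}\Big(1+A\int_IM^{-1}\|\mathsf r_M\|_1\,dt\Big).
$$
Now sum over $i$, using the Cauchy--Schwarz inequality and the last bound of Lemma \ref{mom}:
$$
\sum_i\nu(\Omega_i)\preceq A^{-1/8}(H+AH^{1/2})\lesssim A^{-1/8}H .
$$
Together with \eqref{lower} this proves \eqref{claim}.
\end{proof}

\subsection{Proof of Theorem \ref{thm1}}

The rest follows the scheme of \cite{bo,tao}. We may assume $\delta\le1/\Lambda$.

We first estimate the motion of local mass. Let $\chi$ be a real Schwartz function with $\chi\ge1$ on the unit ball and $\widehat\chi$ supported in the unit ball. For $\chi_R=\chi((x-x_0)/R)$ we claim that
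\begin{equation}\label{mass}
\Big|\frac d{dt}\|\chi_Ru\|_2\Big|\le\big\|[D_m^\alpha,\chi_R]u\big\|_2\lesssim R^{-s}\|u\|_{\dot H^s}.
\end{equation}
The first inequality holds because $W*|u|^2$ is real. For the part $P_{>1/R}u$, the second follows from
$$
|h(\xi+\zeta)-h(\xi)|\lesssim R^{-1}|\xi|^{\alpha-1}\le R^{-s}|\xi|^s\qquad(|\zeta|\le1/R\le|\xi|).
$$
For $P_{\le1/R}u$, subtract $m^\alpha$ from $h$ and use $0\le h-m^\alpha\le|\xi|^\alpha$. The two terms of the commutator are then $\lesssim R^{-\alpha}\|\chi_R\|_{n/s}\|u\|_q$ and $\lesssim R^{-s}\|u\|_{\dot H^s}$, respectively. This proves \eqref{mass}.

Let $\mathcal R_1$ be a run with the largest possible number $J_1$ of intervals, so that $J\preceq J_1+1$. Suppose that a run $\mathcal R_k$ has been chosen, with $J_k$ intervals and total length $\tau_k$. Delete from it all intervals of length at least $\delta\tau_k/2$. There are at most $2/\delta$ of these. If nothing remains, stop and put $K=k$. Otherwise let $\mathcal R_{k+1}$ be a remaining run with the most intervals.

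Then $J_k+1\le(3/\delta)(J_{k+1}+1)$, and so $J_1\le(3/\delta)^K$. Proposition \ref{long} applied to $\mathcal R_{k+1}$ gives $\tau_{k+1}\le\tau_k/2$. Fix a time $t_*$ covered by $\mathcal R_K$. It is covered by every $\mathcal R_k$. We show that each $k$ accounts for a definite part of the energy of $u(t_*)$.

Put $\ell_k=\tau_k^{1/\alpha}$, and choose $I_j\in\mathcal R_k$ with $|I_j|\ge\delta\tau_k$. Then $\delta^C\le N_j\ell_k\le\delta^{-C}$. Center $\chi_R$ at $x_j$. For $t\in I_j'$ and $R\ge1/N_j$, Lemma \ref{bubble} and the decay of the kernel of $P_{N_j}$ give
$$
N_j^{\frac{n-\alpha}2}\preceq N_j^{\frac n2}\|\chi_Ru(t)\|_2+(N_jR)^{-1}N_j^{\frac{n-\alpha}2}\|u(t)\|_q .
$$
Take $R=\delta^{-C_3}\ell_k$ with $C_3$ large. Then $\|\chi_Ru(t)\|_2\ge2\delta^C\ell_k^s$, where $C$ is independent of $C_3$. By \eqref{mass}, this quantity changes by $\preceq\ell_k^\alpha R^{-s}=\delta^{sC_3}\ell_k^s$ between $t$ and $t_*$. Hence
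$$
\|\chi_Ru(t_*)\|_2\ge\delta^C\ell_k^s .
$$
On the other hand, for every $\lambda>0$,
$$
\|\chi_RP_{\le\lambda}u\|_2\preceq R^{\frac n2}\lambda^{\frac{n-\alpha}2},\qquad\|\chi_RP_{>\lambda}u\|_2\preceq\lambda^{-s}.
$$
So for $C_4$ large, the frequencies below $\delta^{C_4}/\ell_k$ and above $\delta^{-C_4}/\ell_k$ are negligible. It follows that
$$
\int_{\delta^{C_4}\le\ell_k|\xi|\le2\delta^{-C_4}}|\xi|^\alpha|\widehat u(t_*,\xi)|^2\,d\xi\ge\delta^{C_5}.
$$

Since $\ell_{k+1}\le2^{-1/\alpha}\ell_k$, each $\xi$ lies in $O(\log(1/\delta))$ of these shells. Summing over $k$ gives $K\delta^{C_5}\lesssim\Lambda\log(1/\delta)$, that is, $K\le\delta^{-C}$. Therefore
$$
J\le\exp(\delta^{-C})\le\exp\exp(\Lambda^C).
$$
By \eqref{piece}, $\|u\|_{X(I_0)}\preceq J$. Proposition \ref{local} and \eqref{pot} now give all the assertions of the theorem.\qed

\section{Existence III: general kernels}

For global existence in $H^s$, only the behavior of $\psi$ at the origin matters.

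\begin{theorem}\label{thm2}
Let $1<\alpha<2$, $n>2\alpha$ and $m\ge0$. Suppose that $0\le\psi\in L^\infty(\R^n)$ is even and continuous at the origin. Then for every $\varphi\in H^{\alpha/2}$, the solution of \eqref{main} is global and belongs to $C_b(\R;H^{\alpha/2})$.
\end{theorem}
\begin{proof}
In this proof constants may depend on $\varphi$, $m$ and $\psi$. The conservation laws bound $\|u(t)\|_{H^s}$ on $I_{\max}$. Fix $t_0\in I_{\max}$. Let $v$ solve the equation with the repulsive kernel $\psi(0)|x|^{-2\alpha}$ and $v(t_0)=u(t_0)$. By Theorem \ref{thm1}, $\|v\|_{X(\R)}\le L$ with $L$ independent of $t_0$. Also $\|v(t)\|_2=\|\varphi\|_2$.

Given $\varepsilon>0$, cut $W-\psi(0)|x|^{-2\alpha}$ at a small radius. This writes it as $W_1+W_2$, where $|W_1|\le\varepsilon|x|^{-2\alpha}$ and $W_2\in L^\infty$. By \eqref{trilinear},
$$
\|(W_1*|v|^2)v\|_Y\lesssim\varepsilon L^3 .
$$
For $W_2$ we have $\|(W_2*(f_1\bar f_2))f_3\|_2\le\|W_2\|_\infty\prod_i\|f_i\|_2$. Combining this with
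$$
\|f\|_{\dot H^s}^2\sim\int\|f(\cdot+y)-f\|_2^2\,|y|^{-n-\alpha}\,dy,
$$
we get
$$
\|(W_2*|v|^2)v\|_{L^1(I;\HH)}\lesssim|I|\,\|W_2\|_\infty\|\varphi\|_2^2\,L .
$$
Choose first $\varepsilon$ and then $\tau>0$ small. On $[t_0-\tau,t_0+\tau]$, the function $v$ solves \eqref{main} with an error of size at most $\varepsilon_0(L)$ in $Y$. By Proposition \ref{local}\,(3), this interval lies in $I_{\max}$. As $\tau$ does not depend on $t_0$, we conclude that $I_{\max}=\R$.
\end{proof}

\begin{remark}
For these $\psi$, Theorem \ref{thm2} and \cite[Theorem 4.3]{chho} together give global existence in $H^{\alpha/2}$ for the defocusing equation in the whole range $0<\gamma\le2\alpha$, $\gamma<n$. We do not know whether continuity at the origin can be omitted when $\gamma=2\alpha$. We do not expect the double exponential in \eqref{bound} to be optimal. The proof uses $\mathsf V\ge0$, so it does not cover large data for the focusing equation.
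\end{remark}

\end{document}
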